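\documentclass{article}

\usepackage{times}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathrsfs}
\usepackage{enumitem}

\def\A{\mathcal A}
\def\C{\mathbb C}
\def\d{\mathrm{d}}
\def\E{\mathbb E}
\def\EE{\mathscr E}
\def\G{\mathcal G}
\def\H{\mathcal H}
\def\O{\mathcal O}
\def\PP{\mathscr P}
\def\R{\mathbb R}
\def\S{\mathbb S}
\def\Z{\mathbb Z}
\def\e{\mathrm{e}}
\def\ltwo{\mathsf{L}^{2}}
\def\ads{{\mathrm{ads}}}
\def\tp{{\mathsf T}}
\def\Tr{\mathop{\mathrm{Tr}}\nolimits}
\def\re{\mathop{\mathrm{Re}}\nolimits}
\def\im{\mathop{\mathrm{Im}}\nolimits}
\def\diam{\mathop{\mathrm{diam}}\nolimits}
\def\dist{\mathop{\mathrm{dist}}\nolimits}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Weyl's law for dissipative systems, \\
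or how many states asymptotically disappear}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the asymptotically disappearing states of $-\Delta+gV$ on $\ltwo(\R^3)$ for large $g$, where $V$ is a fixed smooth, compactly supported, dissipative potential. For almost every $V$, and outside a set of couplings of finite measure, their number is $g^{3+o(1)}$. This is the square of the order given by Weyl's law for bound states. For random fluctuations around a Gevrey potential we find the leading term, which involves the X-ray transform of $\im V$.
\end{abstract}

\section{Introduction}

An absorbing target rarely captures a quantum particle with certainty. For most initial states a part of the wave escapes to infinity. The standard description of this situation is the optical model of Feshbach, Porter and Weisskopf \cite{FPW}, in which the particle evolves under the operator
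\begin{equation*}
H=-\Delta+V,\qquad \im V\le0,
\end{equation*}
on $\H=\ltwo(\R^3)$. For its scattering theory we refer to Martin \cite{Ma}, Davies \cite{Da}, Faupin and Fr\"ohlich \cite{FF}, and Faupin and Nicoleau \cite{FN}. The states which are absorbed in full form the space of \emph{asymptotically disappearing states}
$$
\H_\ads(H):=\big\{f\in\H\mid \lim_{t\to\infty}\|\e^{-itH}f\|=0\big\}.
$$
Suppose that $V$ is bounded and compactly supported, that $\im V<0$ on some open set, and that $0$ is neither an eigenvalue nor a resonance of $-\Delta+\re V$. Then $\H_\ads(H)$ is spanned by the generalized eigenvectors of $H$ \cite[Thm.~6.1]{FF}.

Alexander, Faupin and Richard \cite{AFR} have shown how to read the dimension of this space from the scattering matrix. If the latter is invertible at all energies, their version of Levinson's theorem states that
\begin{equation}\label{eq:Lev}
\frac1{2\pi i}\int_0^\infty\d\lambda\,\Big(\Tr\big(S(\lambda)^{-1}S'(\lambda)\big)+\frac{i}{4\pi\sqrt\lambda}\int V\Big)=-\dim\H_\ads(H).
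\end{equation}
This identifies the dimension with a winding number, but it does not tell how large this number is.

For bound states the corresponding question is settled by Weyl's law: if $V$ is real, then $-\Delta+gV$ has about $(6\pi^2)^{-1}g^{3/2}\int V_-^{3/2}$ eigenvalues for large $g$. Much less is known for complex potentials. The bound of Frank, Laptev and Safronov \cite{FLS} gives $\O(g^4)$ eigenvalues. Explicit computations for discontinuous barriers show that the self-adjoint order can be exceeded. In one dimension a purely imaginary step has a number of eigenvalues of order $g/\log g$, see Cuenin \cite{Cu} and Stepanenko \cite{St}, and also \cite{BS}. The characteristic function of a ball is treated by B\"ogli, Petpradittha and \v Stampach \cite{BPS}. Cuenin and Frank \cite{CF} asked whether such violations of Weyl's law are generic or occur only for special potentials, which power of the coupling appears, and what causes them. We know of no asymptotic formula for the total number of eigenvalues of a non-radial complex potential in the strong coupling limit.

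We prove such a formula. Let $U-iW$ be a smooth, compactly supported potential with $W\ge0$, and set
$$
V=U+Wq-iW.
$$
Here $q$ is a smooth real random function whose $n$-th Fourier coefficient has size $\e^{-\varphi(|n|)}$, for example with $\varphi(t)=\log^2(3+t)$. It may be as small as one wishes, and it does not depend on $g$. For a line $\ell$, let $X(\ell)$ be the integral of $W$ along $\ell$ and let $L(\ell)$ be the diameter of $\ell\cap\{W>0\}$. If $U$ and $W$ are Gevrey functions and $\{W>0\}$ is convex or has a $C^1$ boundary, then almost surely
\begin{equation}\label{eq:main}
\dim\H_\ads(-\Delta+gV)\ \sim\ \frac1{192\,\pi^3}\Big(\frac g{\varphi(g)}\Big)^3\int\d\ell\,L(\ell)\,X(\ell)^3
\end{equation}
as $g\to\infty$ outside a set of finite Lebesgue measure. This is Theorem \ref{thm:Weyl}, which also gives the distribution of the moduli of the eigenvalues. By \eqref{eq:Lev}, it evaluates the integral in Levinson's theorem whenever that theorem applies.

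Formula \eqref{eq:main} has a simple interpretation. A wave of momentum $\xi$ travelling along $\ell$ is damped by the factor $\e^{-gX(\ell)/2|\xi|}$. The fluctuations reflect it with an amplitude close to $\e^{-\varphi(g)}$. If the reflected wave is the larger of the two, reflections can cancel what is transmitted, and complete absorption becomes possible. The right-hand side of \eqref{eq:main} is $(2\pi)^{-3}$ times the volume of the set of classical states inside the target for which this happens. This condition involves a whole line, which is why the law is not local. It also involves the tail of the Fourier transform of $\re V$, so arbitrarily small smooth perturbations can change the order of growth.

The exponent $3$ requires no assumption on $U$ and $W$ beyond smoothness and $W\not\equiv0$, see Theorem \ref{thm:generic}. In dimension three the violation of Weyl's law is therefore generic, which answers the question of \cite{CF}. It also follows that spectral singularities, which are excluded in \eqref{eq:Lev}, occur at arbitrarily large couplings. Our asymptotic statements hold almost surely, and we do not obtain them for a prescribed individual potential.

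That random perturbations make a non-self-adjoint determinant as large as possible is the idea behind the probabilistic Weyl laws of Hager and Sj\"ostrand \cite{HS}, Sj\"ostrand \cite{Sj09,Sj14}, and Bordeaux Montrieux and Sj\"ostrand \cite{BMS}. It is also related to the generic lower bounds for resonances of Christiansen and Hislop \cite{CH}. Those works count eigenvalues or resonances in prescribed regions. For the total number one must also find the energy at which the eigenvalues leave through the continuous spectrum, and this requires the exact exponential size of the determinant.

Section \ref{sec:frame} expresses the counting problem in terms of the scattering determinant. Section \ref{sec:smooth} shows that the slowly varying part of $V$ damps waves without reflecting them. Section \ref{sec:random} contains the only probabilistic estimate, a bound on the inverse of the scattering matrix. The main results are stated and proved in Section \ref{sec:Weyl}.

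\section{Framework and scattering determinant}\label{sec:frame}

Let $B_r$ be the open ball of radius $r$ centered at $0\in\R^3$. We fix real functions $U,W\in C_{\rm c}^\infty(B_1)$ with $W\ge0$ and $W\not\equiv0$, and we set $\Omega:=\{W>0\}$. We also fix a non-decreasing function $\varphi:[0,\infty)\to[1,\infty)$ such that
\begin{equation}\label{eq:phi}
\lim_{t\to\infty}\frac{\varphi(t)}{\log t}=\infty,\qquad
\lim_{\delta\searrow0}\ \limsup_{t\to\infty}\frac{\varphi(t^{1+\delta})}{\varphi(t)}=1 .
\end{equation}
Let $\sigma>0$, and let $(\xi_n)_{n\in\Z^3}$ be independent and uniformly distributed on $[-1,1]$. With $c_n(x):=\cos(n\cdot x)+\sin(n\cdot x)$ we define
\begin{equation}\label{eq:V}
q:=\sigma\sum_{n\in\Z^3}\xi_n\e^{-\varphi(|n|)}c_n,\qquad V:=U+Wq-iW,\qquad H_g:=-\Delta+gV.
\end{equation}
All derivatives of $V$ are bounded by non-random constants. We denote by $N(g)$ the number of eigenvalues of $H_g$, counted with algebraic multiplicity. The couplings for which $0$ is an eigenvalue or a resonance of $-\Delta+g\re V$ form a discrete set. For all other $g$ one has $N(g)=\dim\H_\ads(H_g)$, by the result of \cite{FF} recalled above.

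An oriented line is written $\ell=\{z+s\omega\mid s\in\R\}$ with $\omega\in\S^2$ and $z\in\omega^\perp$, and $\d\ell:=\d\omega\,\d z$. We set
$$
X(\ell):=\int_\R\d s\,W(z+s\omega),\qquad L(\ell):=\diam(\ell\cap\Omega).
$$
The following condition is needed for the constant in \eqref{eq:main}, but not for the exponent.
\begin{enumerate}[label=(G)]
\item $U$ and $W$ belong to some Gevrey class, and $\diam(\ell\cap\overline\Omega)=L(\ell)$ for almost every line meeting $\Omega$.
\end{enumerate}
Its second part holds if $\Omega$ is convex, and by Sard's theorem also if $\Omega$ has a $C^1$ boundary. Recall that a Gevrey function $f$ of order $\gamma$ supported in $B_r$ satisfies
\begin{equation}\label{eq:Gevrey}
|\hat f(\zeta)|\le C\exp\big(r|\im\zeta|-c|\re\zeta|^{1/\gamma}\big).
\end{equation}
All auxiliary cutoffs are taken Gevrey of order $2$.

From now on $g$ is large, and we set
$$
\tau:=\varphi(g),\qquad K:=g/\tau .
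$$
By \eqref{eq:phi} one has $\tau\le(\log g)^C$ and $K^C=\e^{o(\tau)}$. The constants $C,c>0$ and the symbols $o$ and $\O$ are uniform in the realization of $q$, but may depend on parameters which have been fixed. The letter $J$ denotes a fixed compact interval of $(0,\infty)$. We write $\|\cdot\|_O$ for the norm of a function or of an operator in $\ltwo(O)$, $\|\cdot\|_2$ for the Hilbert-Schmidt norm, and $A^\tp$ for the transpose of $A$.

For $k\in\C$ let $R_0(k)$ be the operator with kernel $\e^{ik|x-y|}/4\pi|x-y|$, and let $E(k)f(x):=\int_{\S^2}\d\omega\,\e^{ik\omega\cdot x}f(\omega)$. Then
\begin{equation}\label{eq:Stone}
R_0(k)-R_0(-k)=\kappa\,E(k)E(-k)^\tp,\qquad\kappa:=\frac{ik}{8\pi^2}.
\end{equation}
For a bounded complex potential $Y$ supported in $B_1$ we set
$$
D_Y(k):={\det}_2\big(1+gYR_0(k)\big),\qquad R_Y(k):=R_0(k)\big(1+gYR_0(k)\big)^{-1},
$$
the determinant being taken in $\ltwo(B_1)$. One has $R_Y(k)^\tp=R_Y(k)$ and $\overline{D_Y(k)}=D_{\overline Y}(-\overline k)$. The function $D_Y$ is entire. Its zeros with $\im k>0$ correspond, with multiplicities, to the eigenvalues $k^2\notin[0,\infty)$ of $-\Delta+gY$, see \cite{FLS}. They satisfy
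\begin{equation}\label{eq:location}
|\im k^2|\le Cg,\qquad\re k^2\ge-Cg,\qquad|k|\le Cg,
\end{equation}
where the last bound follows from the standard estimate $\|R_0(k)\|_{B_1}\le C/|k|$ for $\im k\ge0$. We omit the index $Y$ when $Y=V$. By \cite[Lem.~2.2 and 2.6]{AFR}, $H_g$ has no real eigenvalue, and $D$ has no zero with $\re k\ge0$ and $\im k\ge0$.

In the next two lemmas $Y$ ranges over a bounded subset of $\mathsf L^\infty(B_1)$. The first one is a version of Zworski's bound \cite{Zw} which keeps track of $g$.

\begin{Lemma}\label{lem:growth}
The following properties hold.
\begin{enumerate}[label=(\roman*)]
\item $\log|D_Y(k)|\le Cg^2$ if $\im k\ge0$, and $\log|D_Y(k)|\le C(g^2+|k|^3)$ for all $k$.
\item $D_Y$ has at most $C(g^2+r^3)$ zeros with $|k|\le r$.
\item $\int_{KJ}\d a\,\big|\log|D_Y(-a)|\big|\le K^C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
$(i)$ For $\im k\ge0$ use $\|gYR_0(k)\|_2\le Cg$ and $|\det_2(1+A)|\le\exp(\frac12\|A\|_2^2)$. For $\im k<0$ we use \eqref{eq:Stone}, and approximate the exponential in $E(k)$ by its Taylor polynomial of degree less than $m:=\lceil C(|k|+\log g)\rceil$. The polynomials of degree less than $m$ span a space of dimension $m^2$ on $\S^2$. Hence $gYR_0(k)=A+A'$, where $\|A\|_2\le Cg$, the rank of $A'$ is at most $m^2$, $\|A'\|\le\e^{Cm}$ and $|\Tr A'|\le Cg|k|+1$. Choose an orthonormal basis $(f_j)$ with $A'f_j=0$ for $j>m^2$. Hadamard's inequality and the bound $\|(1+A)f_j\|\le\exp\big(\re\langle f_j,Af_j\rangle+\frac12\|Af_j\|^2\big)$ give
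$$
\log|D_Y(k)|\le\tfrac12\|A\|_2^2+m\|A\|_2+Cm^3+|\Tr A'|\le C(g^2+|k|^3).
$$

For $(ii)$ and $(iii)$, recall that
\begin{equation}\label{eq:smallA}
\big|\log|{\det}_2(1+A)|\big|\le\|A\|_2^2\quad\hbox{ if }\|A\|\le\tfrac12 .
\end{equation}
Thus $\log|D_Y(k_0)|\ge-Cg^2$ at the point $k_0=iC'\sqrt g$, for $C'$ large. Jensen's formula centered at $k_0$ gives $(ii)$. The function $Cg^2-\log|D_Y|$ is non-negative and superharmonic in the upper half-plane, so its Poisson integral at $k_0$ is $\O(g^2)$. This gives $(iii)$.
\end{proof}

Zeros will be counted with the following form of Littlewood's lemma.

\begin{Lemma}\label{lem:Littlewood}
Let $\chi\in C_{\rm c}^\infty(\R\setminus\{0\})$ and $|b|\le\tau$. Then the zeros $k_j$ of $D_Y$ satisfy
$$
\sum_j\chi(\re k_j/K)\,(\im k_j-b)_+=\frac1{2\pi}\int_\R\d a\,\chi(a/K)\log|D_Y(a+ib)|+o(K^3).
$$
\end{Lemma}

\begin{proof}
Let $y_0:=K^{1/4}$. If $|a|\asymp K$ and $y\ge y_0$, then $\|gYR_0(a+iy)\|\le Cg/(Ky)\le\frac12$ and $\|gYR_0(a+iy)\|_2^2\le Cg^2/y$. By \eqref{eq:smallA}, $D_Y$ has no zero there and $\big|\log|D_Y|\big|\le Cg^2/y_0$. Let $\eta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We apply the identity $\Delta\log|D_Y|=2\pi\sum_j\delta_{k_j}$ to the function $\chi(a/K)(y-b)_+\eta(y/y_0)$. Its Laplacian is $\chi(a/K)\delta(y-b)$ plus two terms.

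The first term is $\O(1/y_0)$ and is supported in $y_0\le y\le2y_0$. It contributes $\O(Kg^2/y_0)$. The second one is $\O(y_0/K^2)$. Its support is covered by $\O(K/y_0)$ discs of radius $4y_0$ centered on the line $y=y_0$. By Lemma \ref{lem:growth}$(i)$ and the sub-mean value inequality, the mean of $\big|\log|D_Y|\big|$ over each disc is $\O(K^3)$. This term therefore contributes $\O(K^2y_0^2)$. Both errors are $o(K^3)$.
\end{proof}

We now introduce the scattering solutions and the scattering matrix,
$$
\Psi_Y(k):=\big(1-R_Y(k)gY\big)E(k),\qquad S_Y(k):=1-\kappa\,E(-k)^\tp gY\,\Psi_Y(k).
$$
For $k>0$, $S_Y(k)$ is the scattering matrix of \cite[Lem.~2.9]{AFR} at the energy $k^2$. The following identities are classical.

\begin{Lemma}\label{lem:S}
Suppose that $D_Y(k)\ne0$. Then
\begin{equation}\label{eq:DS}
D_Y(-k)=D_Y(k)\,\det S_Y(k)\,\exp\Big(\frac{igk}{2\pi}\int Y\Big).
\end{equation}
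If also $D_Y(-k)\ne0$, then
\begin{equation}\label{eq:Sinv}
S_Y(k)^{-1}=1+\kappa\,\Psi_Y(-k)^\tp gY\,E(k).
\end{equation}
If moreover $D_{Y+Y'}(k)\ne0$, then with $Z:=(1+gY'R_Y(k))^{-1}gY'$ one has
\begin{equation}\label{eq:twopot}
S_Y(k)^{-1}S_{Y+Y'}(k)=1-\kappa\,\Psi_Y(-k)^\tp Z\,\Psi_Y(k).
\end{equation}
\end{Lemma}

\begin{proof}
Set $T_\pm:=1+gYR_0(\pm k)$, so that $S_Y(k)=1-\kappa E(-k)^\tp T_+^{-1}gYE(k)$. By \eqref{eq:Stone}, $T_-=T_+-\kappa gYE(k)E(-k)^\tp$, and the product formula for $\det_2$ \cite[Chap.~9]{Si} gives \eqref{eq:DS}. Let $S'$ be the right-hand side of \eqref{eq:Sinv}. The same relation between $T_+$ and $T_-$ gives
$$
S'E(-k)^\tp T_+^{-1}=E(-k)^\tp T_-^{-1}=\Psi_Y(-k)^\tp .
$$
This implies $S'S_Y(k)=1$. It also implies \eqref{eq:twopot}, because the resolvent equation yields $S_{Y+Y'}(k)-S_Y(k)=-\kappa E(-k)^\tp T_+^{-1}Z\Psi_Y(k)$.
\end{proof}

These determinants will be estimated by means of the inequality
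\begin{equation}\label{eq:rankone}
\Big|\det\Big(1+\sum_\alpha A_\alpha\Big)\Big|\le\prod_\alpha\big(1+\|A_\alpha\|\big)
\end{equation}
for operators $A_\alpha$ of rank one with summable norms. It follows from the expansion in principal minors and the bound $|\det(\langle v_\alpha,u_\beta\rangle)|\le\prod\|u_\alpha\|\|v_\alpha\|$. To obtain the sharp constant we need a decomposition of $\ltwo(\S^2)$ into beams with almost no redundancy. The construction is that of \cite{DGM}.

\begin{Lemma}\label{lem:frame}
Fix $\varepsilon\in(0,1)$, and let $a=tK$ with $t\in J$. There are functions $e_\alpha\in\ltwo(\S^2)$ with $\sum_\alpha|e_\alpha\rangle\langle e_\alpha|=1$, and lines $\ell_\alpha=\{z_\alpha+s\omega_\alpha\}$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $e_\alpha$ is supported within distance $CK^{-1/2}$ of $\omega_\alpha$.
\item For each $t$, the measure $K^{-2}\sum_\alpha\delta_{\ell_\alpha}$ converges vaguely to $(1+3\varepsilon)^2(t/2\pi)^2\d\ell$. Uniformly in $t$, there are $\O(K^2)$ indices with $|z_\alpha|\le4$.
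\item If $k=a+ib$ with $|b|\le\tau$, then $\Phi_\alpha:=E(k)e_\alpha$ satisfies
$$
|\Phi_\alpha(x)|+|\nabla\Phi_\alpha(x)|\le K^C\exp\big(-bs-cK^{1/4}|z-z_\alpha|^{1/2}\big)
$$
for $x=z+s\omega_\alpha\in B_3$, $z\perp\omega_\alpha$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $h:=K^{-1/2}$. Cut the sphere into $\lceil\pi/h\rceil$ bands of equal width in latitude. Cut the band with mean polar angle $\vartheta$ into $\lceil2\pi h^{-1}\sin\vartheta\rceil$ equal cells. Apart from $\O(1/h)$ cells near the poles, each cell has area $h^2(1+o(1))$, and its projection on the tangent plane at its center $\omega_j$ lies in a square of side $h(1+o(1))$. Convolve the characteristic functions of the cells with a rotation invariant Gevrey kernel of radius $\varepsilon h$, and normalize. This gives functions $\chi_j$ with $\sum_j\chi_j^2=1$ which obey uniform Gevrey bounds at the scale $h$. In the coordinates $\omega=p+\sqrt{1-p^2}\,\omega_j$, $p\perp\omega_j$, the support of $\chi_j$ lies in a square of side $h_j=(1+3\varepsilon)h$. For the polar cells we take $h_j=Ch$.

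For $\alpha=(j,n)$ with $n\in\Z^2$, and with axes parallel to the sides of the square, set
$$
\omega_\alpha:=\omega_j,\qquad z_\alpha:=\frac{2\pi n}{ah_j},\qquad e_\alpha:=h_j^{-1}\chi_j\,(1-p^2)^{1/4}\e^{-iaz_\alpha\cdot p}.
$$
Since $\d\omega=(1-p^2)^{-1/2}\d p$, Parseval's identity gives $\sum_n|\langle e_\alpha,f\rangle|^2=\|\chi_jf\|^2$. Hence $\sum_\alpha|e_\alpha\rangle\langle e_\alpha|=1$. Properties $(i)$ and $(ii)$ follow from the construction. Finally,
$$
\Phi_\alpha(x)=\frac{\e^{iks}}{h_j}\int\d p\ \e^{ia(z-z_\alpha)\cdot p}\ \chi_j\,(1-p^2)^{-1/4}\,\e^{iks(\sqrt{1-p^2}-1)-bz\cdot p}.
$$
As $|k|h^2\le C$, the amplitude is uniformly Gevrey in the variable $p/h$. Then $(iii)$ follows from \eqref{eq:Gevrey}.
\end{proof}

We call $\alpha$ \emph{central} if $|z_\alpha|\le4$. By $(iii)$, the other indices satisfy
\begin{equation}\label{eq:far}
\sum_{\alpha\ \text{not central}}\|\Phi_\alpha\|_{B_3}^{1/2}\le\exp(-K^{1/5}).
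\end{equation}

\section{About the slowly varying part of the potential}\label{sec:smooth}

In this section we assume (G). We introduce the scales
$$
\Lambda:=K\tau^{-10},\qquad\varrho:=K\tau^{-5},\qquad\mu:=\tau^3,\qquad M:=\lfloor\tau^4\rfloor .
$$
Let $q_\flat$ be the part of the series \eqref{eq:V} with $|n|\le\Lambda$, and set
$$
Y_\pm:=U+Wq_\flat\mp iW,\qquad V_\sharp:=V-Y_+=W(q-q_\flat).
$$
The remainder $V_\sharp$ is real and vanishes outside $\Omega$. By \eqref{eq:phi} one has $\varphi(\Lambda)/\tau\to1$, and therefore
\begin{equation}\label{eq:Vsharp}
\|V_\sharp\|_\infty\le\e^{-(1-o(1))\tau}.
\end{equation}
By \eqref{eq:Gevrey}, $Y_\pm$ differs in $\mathsf L^\infty$ by at most $\exp(-K^c)$ from a function $\tilde Y_\pm$ whose Fourier transform is supported in $|\xi|\le2\Lambda$.

We fix a constant $C_1\ge1$ and consider
\begin{equation}\label{eq:region}
k=a+ib,\qquad K/C_1\le a\le C_1g,\qquad|b|\le C_1\tau .
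\end{equation}
Let $\vartheta$ be a cutoff equal to $1$ on $[0,40]$ and to $0$ on $[41,\infty)$. Let $r(\zeta)$, $\zeta\in\C^3$, be the Fourier transform of $\vartheta(|x|)\e^{ik|x|}/4\pi|x|$, and let $P:=-i\nabla$. Then $r(P)$ and $R_0(k)$ have the same kernel on $B_3\times B_3$. We set $r_1(\zeta):=(\zeta\cdot\zeta-k^2)r(\zeta)-1$. As in Faddeev's construction \cite{Fa}, we shall shift the momentum into the complex domain.

\begin{Lemma}\label{lem:multiplier}
Let $k$ satisfy \eqref{eq:region}, and let $\xi\in\R^3$ and $\omega\in\S^2$.
\begin{enumerate}[label=(\roman*)]
\item If $\big||\xi|-a\big|\ge\varrho/2$, then $|r(\xi)|\le C/(a\varrho)$.
\item If $|\xi-a\omega|\le4\varrho$, then $|r_1(\xi-i\mu\omega)|\le\e^{-30\mu}$ and $|r(\xi-i\mu\omega)|\le C/(a\mu)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $m^2=\zeta\cdot\zeta$, then $r(\zeta)=\int_0^\infty\d t\,\vartheta(t)\e^{ikt}m^{-1}\sin(mt)$. An integration by parts gives
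$$
r_1(\zeta)=\frac{(m-k)\Theta(k+m)+(m+k)\Theta(k-m)}{2m},\qquad\Theta(w):=\int\d t\,\vartheta'(t)\e^{iwt}.
$$
One has $|\Theta(w)|\le C\exp(41|\im w|-c|\re w|^{1/2})$, and $|\Theta(w)|\le C\e^{-40\im w}$ if $\im w\ge0$.

In case $(i)$ we take $m=|\xi|$. Then $|\re(k\pm m)|\ge\varrho/2$, and so $r_1(\xi)=o(1)$. For $m\le1$ this follows from the maximum principle on the circle $|m|=1$. Moreover $|m^2-k^2|\ge a\varrho/2$.

In case $(ii)$ one has $\zeta\cdot\zeta-(|\xi|-i\mu)^2=2i\mu(|\xi|-\omega\cdot\xi)=\O(\mu\varrho^2/a)$, so that $m=|\xi|-i\mu+o(1)$. Thus $\im(k-m)\ge0.9\mu$ and $\re(k+m)\ge a$. Both bounds follow.
\end{proof}

Given $\omega\in\S^2$, we write $x=z+s\omega$ with $z\perp\omega$. We say that $f$ is \emph{directed along $\omega$} if it is supported in $B_3$, if $\|f\|\le\e^{\tau^2}$, and if the Fourier transform of $\e^{-\mu s}f$ has norm at most $\e^{-\tau^4}$ outside the ball $|\xi-a\omega|\le3\varrho$. A real Lipschitz function $\theta$ on the slab $|s|\le3$ is \emph{admissible for $Y_\pm$} if $|\theta|\le2\tau^2$, $|\nabla\theta|\le2\tau^2$, and
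\begin{equation}\label{eq:admissible}
\omega\cdot\nabla\theta\le\pm\frac{gW}{2a}+b-1 .
\end{equation}
We also fix $\chi_0\in C_{\rm c}^\infty(B_3;[0,1])$ equal to $1$ on $B_2$, and we write $b_-:=\max(-b,0)$.

\begin{Proposition}\label{prop:smooth}
Suppose that (G) holds and that $k$ satisfies \eqref{eq:region}. Then $D_{Y_\pm}(k)\ne0$ and
\begin{equation}\label{eq:Rbounds}
\|R_{Y_+}(k)\|_{B_2}\le K\e^{6b_-},\qquad\|R_{Y_-}(k)\|_{B_2}\le K\e^{6b_-+3g\|W\|_\infty/a}.
\end{equation}
If $f$ is directed along $\omega$ and $\theta$ is admissible for $Y_\pm$, then
\begin{equation}\label{eq:weighted}
\|\e^\theta R_{Y_\pm}(k)f\|_{B_2}\le\|\e^\theta f\|+1 .
\end{equation}
\end{Proposition}

\begin{proof}
We write $Y$ and $\tilde Y$ for $Y_\pm$ and $\tilde Y_\pm$. Error terms are measured in $\ltwo$.

$(i)$ We first construct an approximate solution for a directed $f$. Let $f'$ be obtained from $\e^{-\mu s}f$ by restricting its Fourier transform to $|\xi-a\omega|\le3\varrho$. Then $\|f'\|\le\e^{4\mu}$. With $r_\mu:=r(P-i\mu\omega)=\e^{-\mu s}r(P)\e^{\mu s}$, set
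$$
v:=\sum_{n<M}(-g\tilde Yr_\mu)^nf',\qquad w:=r_\mu v,\qquad u:=\e^{\mu s}w .
$$
Since $2M\Lambda\le\varrho$, all terms of the sum have their Fourier transforms supported in $|\xi-a\omega|\le4\varrho$. By Lemma \ref{lem:multiplier}$(ii)$, each factor $g\tilde Yr_\mu$ multiplies the norm by at most $Cg/(a\mu)\le\e^{-1}$. Hence $\|v\|\le2\e^{4\mu}$ and
\begin{equation}\label{eq:Neumann}
v+gYw=\e^{-\mu s}f+\O(\e^{-\tau^4/2}).
\end{equation}
Together with the bound on $r_1$, this gives
\begin{equation}\label{eq:approx}
(-\Delta+gY-k^2)u=f+\e^{\mu s}\,\O(\e^{-25\mu}).
\end{equation}
Moreover $u=r(P)\e^{\mu s}v$, and the kernel of $r(P)$ is supported in $|x-y|\le41$ and has $\mathsf L^1$-norm at most $\e^{C\tau}$. Since $f-gYu$ is supported in $B_3$, \eqref{eq:Neumann} also gives
\begin{equation}\label{eq:outgoing}
\|R_0(k)(f-gYu)-u\|_{B_3}\le\e^{-\tau^4/3}.
\end{equation}

$(ii)$ Next we estimate $u$. Extend an admissible $\theta$ continuously outside the slab by requiring $\omega\cdot\nabla\theta=-\mu$ there. Then \eqref{eq:admissible} holds everywhere, and $\theta_1:=\theta+\mu s$ satisfies $|\theta_1|\le4\mu$ and $|\nabla\theta_1|\le2\mu$. In particular $|\theta_1(x)-\theta_1(y)|\le8\mu|x-y|^{1/2}$. Because of the Fourier support of $w$, the function $(\nabla-ia\omega)w$ is the convolution of $w$ with a kernel bounded by $C\varrho^4\exp(-c(\varrho|x|)^{1/2})$. As $\mu\ll\varrho^{1/2}$, Schur's test yields
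$$
\|\e^{\theta_1}(\nabla-ia\omega)w\|\le C\varrho\,\|\e^{\theta_1}w\|=C\varrho\,\|\e^\theta u\|.
$$
We integrate by parts and use that $\e^{2\theta}\im(\overline u\nabla u)=\e^{2\theta_1}\im(\overline w\nabla w)$. This gives
\begin{align*}
\im\int\e^{2\theta}\,\overline u\,(-\Delta+gY-k^2)u
&=\int\e^{2\theta}\big(2a\,\omega\cdot\nabla\theta\mp gW-2ab\big)|u|^2+\O(\mu\varrho)\|\e^\theta u\|^2\\
&\le-a\|\e^\theta u\|^2,
\end{align*}
by \eqref{eq:admissible} and because $\mu\varrho=o(a)$. From \eqref{eq:approx} we conclude that
\begin{equation}\label{eq:uweighted}
\|\e^\theta u\|\le\|\e^\theta f\|+\e^{-20\mu}.
\end{equation}

$(iii)$ Now let $f\in\ltwo(B_2)$ have norm $1$. Divide the shell $\big||\xi|-a\big|<\varrho$ into at most $\tau^C$ sets $\Sigma_j$, $j\ge1$, each contained in a ball $|\xi-a\omega_j|\le2\varrho$. Let $\Sigma_0$ be the complement of the shell. Then $f=\sum_jf_j$ with $f_j:=\chi_01_{\Sigma_j}(P)f$.

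For $j\ge1$, \eqref{eq:Gevrey} shows that $f_j$ is directed along $\omega_j$. Let $u_j$ be the function given by step $(i)$. The weight $\theta=-\nu s$ is admissible with $\nu:=1+b_-$ for $Y_+$, and with $\nu:=1+b_-+g\|W\|_\infty/2a$ for $Y_-$. Hence $\|u_j\|_{B_3}\le2\e^{6\nu}$ by \eqref{eq:uweighted}.

For $j=0$ we repeat step $(i)$ with $0$ in place of $\mu$. We restrict the Fourier transform of $f_0$ to $\big||\xi|-a\big|\ge3\varrho/4$ and use Lemma \ref{lem:multiplier}$(i)$. This gives a function $u_0$ with $\|u_0\|\le1$ which satisfies \eqref{eq:outgoing}.

The map $Q:f\mapsto f-gY\sum_ju_j$ is linear on $\ltwo(B_2)$, and \eqref{eq:outgoing} gives
$$
\|(1+gYR_0(k))Q-1\|_{B_2}\le\e^{-\tau^4/4}.
$$
Thus $1+gYR_0(k)$ is surjective, hence invertible. Since $R_0(k)Qf=\sum_ju_j+o(1)$ in $\ltwo(B_2)$, we obtain \eqref{eq:Rbounds}. Finally, for a directed $f$, \eqref{eq:outgoing} and \eqref{eq:Rbounds} imply $\|R_Y(k)f-u\|_{B_2}\le\e^{-\tau^4/4}$. Then \eqref{eq:weighted} follows from \eqref{eq:uweighted}.
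\end{proof}

\begin{Corollary}\label{cor:free}
Suppose that (G) holds.
\begin{enumerate}[label=(\roman*)]
\item $D_{Y_+}$ has no zero with $|\re k|\in KJ$ and $\im k\ge-\tau$.
\item If $\re k\in KJ$ and $|\im k|\le\tau/20$, then $\|gV_\sharp R_{Y_+}(k)\|_{B_2}\le\frac12$ and $D(k)\ne0$.
\item All eigenvalues $\lambda$ of $H_g$ satisfy $|\lambda|^{1/2}\le CK$.
\end{enumerate}
\end{Corollary}

\begin{proof}
$(i)$ For $\im k\ge C_1\tau$ and $C_1$ large one has $\|gY_+R_0(k)\|<1$. Otherwise apply Proposition \ref{prop:smooth}, using $\overline{D_{Y_+}(k)}=D_{Y_-}(-\overline k)$ if $\re k<0$.

$(ii)$ This follows from \eqref{eq:Vsharp}, \eqref{eq:Rbounds} and the identity
$$
1+gVR_0=(1+gV_\sharp R_{Y_+})(1+gY_+R_0).
$$

$(iii)$ Let $-a+ib$ be a zero of $D$ with $b>0$ and $a\ge(1+6\|W\|_\infty)K$. By \eqref{eq:location}, $k=a+ib$ satisfies \eqref{eq:region}, and it is a zero of $D_{\overline V}$. But $\overline V=Y_-+V_\sharp$, and $\|gV_\sharp R_{Y_-}(k)\|_{B_2}\le\e^{-\tau/2+o(\tau)}<1$, which is a contradiction. Hence $a\le CK$ for all zeros with $b>0$, and $b^2\le a^2+Cg$ by \eqref{eq:location}.
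\end{proof}

We can now follow a single beam through the target.

\begin{Lemma}\label{lem:beam}
Suppose that (G) holds. Let $k=a+ib$ with $a\in KJ$ and $|b|\le\tau$, let $\alpha$ be central, and let $O\subset B_1$ be open. Then
$$
\|\Psi_{Y_\pm}(k)e_\alpha\|_O\le\e^{o(\tau)}\sup_s\,\exp\Big(-bs\mp\frac g{2a}\int_{-\infty}^s\d s'\,W(z_\alpha+s'\omega_\alpha)\Big)+\e^{-\tau^{3/2}/2},
$$
where $s$ ranges over the values with $\dist(z_\alpha+s\omega_\alpha,O)\le\varepsilon$.
\end{Lemma}

\begin{proof}
Let $\omega:=\omega_\alpha$ and $f:=[\Delta,\chi_0]\Phi_\alpha$. Since $\chi_0\Phi_\alpha=-R_0(k)f$, one has $\Psi_{Y_\pm}(k)e_\alpha=-R_{Y_\pm}(k)f$ on $B_2$. The function $\e^{-\mu s}f$ is a superposition of the functions
$$
\e^{ia\omega'\cdot x}\,\e^{-\mu s-b\omega'\cdot x}\big(2ik\,\omega'\cdot\nabla\chi_0+\Delta\chi_0\big),\qquad|a\omega'-a\omega|\le CK^{1/2}.
$$
By \eqref{eq:Gevrey}, $f$ is therefore directed along $\omega$. The weight
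$$
\theta:=(b-1)s\pm\frac g{2a}\int_{-\infty}^s\d s'\,W(z+s'\omega)-\tau^{3/2}(s-1)_++\tau^2\min(|z-z_\alpha|,1)
$$
is admissible for $Y_\pm$. On the support of $f$ one has $|x|\ge2$. If the integral in $\theta$ does not vanish at such a point, then $|z|<1$ and $s>-1$. It follows that $s\ge\sqrt3$, and the third term dominates the second. The last term is dominated by the decay in Lemma \ref{lem:frame}$(iii)$. Hence $\|\e^\theta f\|\le K^C$, and \eqref{eq:weighted} gives
$$
\|\Psi_{Y_\pm}(k)e_\alpha\|_O\le K^C\sup_O\e^{-\theta}.
$$
Where $|z-z_\alpha|\ge\tau^{-1/2}$ one has $-\theta\le C\tau-\tau^{3/2}$ on $B_1$. At the other points, replacing $z$ by $z_\alpha$ in the integral changes $\theta$ by $\O(\tau^{1/2})$.
\end{proof}

\section{About the fluctuations}\label{sec:random}

In this section (G) is not assumed. For $a>0$ we set
$$
\A(a):=\|R(-a)\|_{B_2},\qquad B_\pm:=W^{1/2}R(\pm a)W^{1/2},
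$$
with $\A(a)=\infty$ on the discrete set where $D(-a)=0$. By \eqref{eq:Sinv}, $\A(a)$ controls $S(a)^{-1}$. We show that $\A(a)$ is seldom much larger than $\e^\tau$.

The first step is deterministic: if $\A(a)$ is large, then $\log D(-a)$ has a large second derivative in one of the directions of the perturbation. As in \cite{Sj09}, the symmetry $R^\tp=R$ is essential. For a fixed $\delta\in(0,1)$, let $\PP$ be the set of the functions $c_n+c_{n'}$ with $|n|,|n'|\le K^{1+\delta}$.

\begin{Lemma}\label{lem:Hessian}
If $a\in KJ$ and $D(-a)\ne0$, then
$$
\A(a)^2\le K^C\Big(1+\max_{p\in\PP}\big|\Tr(pB_-pB_-)\big|\Big).
$$
\end{Lemma}

\begin{proof}
We use the following non-trapping estimate, which is a special case of \cite[Thm.~1.1]{PV} for the index $a^2-gY$. If $Y$ is real and ranges over a bounded subset of $C^1_{\rm c}(B_1)$, and if $a^2/g$ is large enough, then $\|R_Y(\pm a)\|_{B_2}\le C/a$. We take $Y=\re V$ and iterate the resolvent equation twice. This gives
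\begin{equation}\label{eq:RB}
\|R(\pm a)\|_{B_2}\le K(1+\|B_\pm\|).
\end{equation}
For $k$ in the open first quadrant and $u=R(k)W^{1/2}f$, the imaginary part of $\langle u,(H_g-k^2)u\rangle$ gives $g\|W^{1/2}u\|\le\|f\|$. Hence $\|B_+\|\le1/g$ and $\|R(a)\|_{B_2}\le2K$. The equation $R=R_0-R_0gVR$ then yields $\|B_+\|_2\le K^C$.

We may assume that $\A:=\A(a)\ge2K$. The kernel $T(x,y)$ of $R(-a)-R(a)$ is symmetric, and it solves $(-\Delta+gV-a^2)T=0$ in each variable. Since $g+a^2\le CK^2$, interior elliptic estimates give
$$
\sup_{B_1}|\partial^\gamma u|\le C_\gamma K^{|\gamma|+2}\|u\|_{B_2}
$$
for all solutions $u$ of this equation. Applying this in both variables, we find that $F(x,y):=W(x)W(y)T(x,y)^2$ satisfies
\begin{equation}\label{eq:Fder}
\|\partial^\gamma F\|_\infty\le C_\gamma K^{|\gamma|+8}\A^2 .
\end{equation}
The kernel of $B:=B_--B_+$ has modulus $|F|^{1/2}$. Hence $\|B\|_2\le CK^4\A$, and \eqref{eq:RB} gives $\A^2\le CK^2(1+\|F\|_\infty)$.

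We expand $F$ on $(-\pi,\pi)^6$ in the orthogonal basis $c_n(x)c_{n'}(y)$. By \eqref{eq:Fder} with $|\gamma|$ large, the terms with $\max(|n|,|n'|)>K^{1+\delta}$ contribute at most $K^{-3}\A^2$ to $\|F\|_\infty$. Therefore
$$
\A^2\le K^C\Big(1+\max_{|n|,|n'|\le K^{1+\delta}}\Big|\iint c_n(x)c_{n'}(y)F(x,y)\Big|\Big).
$$
By the symmetry of $T$, the integral equals $\Tr(c_nBc_{n'}B)$. It differs from $\Tr(c_nB_-c_{n'}B_-)$ by at most $K^C\A$, and this error is absorbed in the left-hand side. The statement follows by polarization.
\end{proof}

The second step is a fractional moment estimate, in the spirit of \cite{AM}.

\begin{Proposition}\label{prop:Wegner}
Let $\varepsilon\in(0,1)$. For large $g$, the event
$$
\G_\varepsilon:=\Big\{\int_{KJ}\d a\,\A(a)^{1/2}\le\e^{(1+\varepsilon)\tau/2}\Big\}
$$
has probability at least $1-\e^{-\varepsilon\tau/4}$.
\end{Proposition}

\begin{proof}
Fix $p=c_n+c_{n'}\in\PP$ and $a\in KJ$, and consider the entire function $d(y):=D_{V+yWp}(-a)$. Where it does not vanish, $(\log d)''(y)$ equals $-g^2\Tr(pB_-pB_-)$ computed for the potential $V+yWp$. By Lemma \ref{lem:growth}$(i)$, $\log|d(y)|\le Cg^2$ for $|y|\le8$.

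Suppose that $d(0)\ne0$, and let $m(a):=g^2+\big|\log|D(-a)|\big|$. By Jensen's formula, $d$ has at most $Cm(a)$ zeros $y_j$ with $|y_j|\le4$. The Borel-Carath\'eodory inequality then gives
$$
|(\log d)''(y)|\le\sum_j|y-y_j|^{-2}+Cm(a),\qquad|y|\le1 .
$$
With $\eta:=\frac12\sigma\e^{-\varphi(K^{1+\delta})}$ it follows that
\begin{equation}\label{eq:line}
\frac1{2\eta}\int_{-\eta}^\eta\d y\,|(\log d)''(y)|^{1/4}\le Cm(a)\,\eta^{-1/2}.
\end{equation}

Replacing $q$ by $q+yp$ with $|y|\le\eta$ shifts $\xi_n$ and $\xi_{n'}$ by at most $1$, and leaves the other variables unchanged. Let $\E'$ be the expectation when $\xi_n$ and $\xi_{n'}$ are uniformly distributed on $[-2,2]$. Then $\E f(q)\le4\E'f(q+yp)$ for every $f\ge0$. We average this inequality over $y$ and use \eqref{eq:line} and Lemma \ref{lem:growth}$(iii)$. We obtain
$$
\E\int_{KJ}\d a\,\big|\Tr(pB_-pB_-)\big|^{1/4}\le C\eta^{-1/2}\,\E'\int_{KJ}\d a\,m(a)\le K^C\eta^{-1/2}.
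$$
The set $\PP$ has at most $K^C$ elements. By Lemma \ref{lem:Hessian}, the same bound holds for $\E\int_{KJ}\d a\,\A(a)^{1/2}$. By \eqref{eq:phi} we can choose $\delta$ so small that $K^C\eta^{-1/2}\le\e^{(1+\varepsilon/2)\tau/2}$ for large $g$. Markov's inequality concludes the proof.
\end{proof}

Note that $\e^{-\varepsilon\tau/4}=\O(g^{-\infty})$, meaning that it is $\O(g^{-m})$ for every $m$.

\section{Weyl's law}\label{sec:Weyl}

We write the zeros of $D$ with negative real part as $k_j=-t_jK+i\beta_j\tau$. Those with $\beta_j>0$ correspond to the eigenvalues of $H_g$. Fix a non-negative $\chi\in C_{\rm c}^\infty\big((0,\infty)\big)$ supported in $J$, and set
$$
I_g(\beta):=K^{-3}\sum_j\chi(t_j)(\beta_j-\beta)_+ .
$$
For $|\beta|\le1$, Lemma \ref{lem:Littlewood} gives
\begin{equation}\label{eq:Ig}
I_g(\beta)=\frac1{2\pi\tau K^2}\int\d t\,\chi(t)\log|D(-tK+i\beta\tau)|+o(1).
\end{equation}
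The number of eigenvalues, weighted by $\chi$, is governed by the slope of this convex function at $0$. We shall determine it from an upper bound near $0$ and a lower bound at $0$.

For $\varepsilon\ge0$ and a line $\ell=\{z+s\omega\}$ define
$$
\Gamma_\varepsilon(\ell,t,\beta):=\max_{s,s'}\int_s^{s'}\d s''\,\Big(\frac{W(z+s''\omega)}{2t}-\beta\Big),
$$
where $z+s\omega$ and $z+s'\omega$ range over the points of $\ell$ at distance at most $\varepsilon$ from $\overline\Omega$. If there are no such points we set $\Gamma_\varepsilon:=-\infty$. The limiting function will be
$$
I(\beta):=\frac1{8\pi^3}\int\d t\,\chi(t)\,t^2\int\d\ell\,\big(\Gamma_0(\ell,t,\beta)-1\big)_+ .
$$

\begin{Proposition}\label{prop:upper}
Suppose that (G) holds, and let $|\beta|\le1/20$. Then $I_g(\beta)\le I(\beta)+o(1)$, uniformly in the realization of $q$.
\end{Proposition}

\begin{proof}
Let $k=tK-i\beta\tau$ with $t\in J$. By \eqref{eq:DS} and \eqref{eq:Vsharp},
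\begin{align*}
\log|D(-k)|={}&\log\big|\det\big(S_{Y_+}(k)^{-1}S(k)\big)\big|\\
&+\log|D_{Y_+}(-k)|-\log|D_{Y_+}(k)|+\log|D(k)|+o(1).
\end{align*}
The three determinants on the second line have no zeros above the lines on which they are evaluated. This follows from Corollary \ref{cor:free} and from the absence of zeros of $D$ in the first quadrant. By Lemma \ref{lem:Littlewood}, they contribute $o(1)$ to \eqref{eq:Ig}.

For the remaining term we use \eqref{eq:twopot} with $Y=Y_+$ and $Y'=V_\sharp$. One has $Z=1_\Omega Z1_\Omega$, and $\|\kappa Z\|\le\e^{-(1-o(1))\tau}$ by Corollary \ref{cor:free}$(ii)$. We permute the factors in the determinant and insert the decomposition of Lemma \ref{lem:frame}. Since $\Psi_{Y_+}(-k)\overline{e_\alpha}$ is the complex conjugate of $\Psi_{Y_-}(\overline k)e_\alpha$, inequality \eqref{eq:rankone} gives
$$
\log\big|\det\big(S_{Y_+}(k)^{-1}S(k)\big)\big|\le\sum_\alpha\log\Big(1+\|\kappa Z\|\,\|\Psi_{Y_+}(k)e_\alpha\|_\Omega\,\|\Psi_{Y_-}(\overline k)e_\alpha\|_\Omega\Big).
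$$
By \eqref{eq:Rbounds} and \eqref{eq:far}, the indices which are not central contribute $o(1)$. For central $\alpha$, Lemma \ref{lem:beam} bounds the product of the last two norms by $\exp\big(\tau\Gamma_\varepsilon(\ell_\alpha,t,\beta)+o(\tau)\big)+1$. The sum is therefore at most
$$
\tau\sum_\alpha\big(\Gamma_\varepsilon(\ell_\alpha,t,\beta)-1\big)_++o(\tau K^2).
$$
The function $(\Gamma_\varepsilon-1)_+$ is bounded, compactly supported and upper semicontinuous in $\ell$, and it is not random. By \eqref{eq:Ig}, Lemma \ref{lem:frame}$(ii)$ and Fatou's lemma,
$$
I_g(\beta)\le\frac{(1+3\varepsilon)^2}{8\pi^3}\int\d t\,\chi(t)\,t^2\int\d\ell\,\big(\Gamma_\varepsilon(\ell,t,\beta)-1\big)_++o(1).
$$
Finally, $\Gamma_\varepsilon$ decreases to $\Gamma_0$ as $\varepsilon\searrow0$.
\end{proof}

\begin{Proposition}\label{prop:lower}
On the event $\G_\varepsilon$ one has
$$
I_g(0)\ge\frac1{8\pi^3}\int\d t\,\chi(t)\,t^2\int\d\ell\,\Big(\frac{X(\ell)}{2t}-1_{\{|z|\le4\}}\Big)-C\varepsilon-o(1),
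$$
with $C$ independent of $\varepsilon$. If (G) holds, then $I_g(0)\ge I(0)-C\varepsilon-o(1)$ on $\G_\varepsilon$.
\end{Proposition}

\begin{proof}
Let $a=tK$ with $t\in J$ and $D(-a)\ne0$. Since $\int\d\ell\,X(\ell)=4\pi\int W$, identity \eqref{eq:DS} reads
\begin{equation}\label{eq:real}
\log|D(-a)|=\log|D(a)|+\tau\Big(\frac a{2\pi}\Big)^2\int\d\ell\,\frac{X(\ell)}{2t}-\log|\det S(a)^{-1}|.
\end{equation}
The first term on the right contributes $o(1)$ to \eqref{eq:Ig}, again by Lemma \ref{lem:Littlewood}. By \eqref{eq:Sinv} and \eqref{eq:rankone},
$$
\log|\det S(a)^{-1}|\le\sum_\alpha\log\big(1+K^C\|\psi_\alpha\|_{B_1}\big),\qquad\psi_\alpha:=\Psi(-a)\overline{e_\alpha}.
$$
Set $n(a):=\log_+\big(\A(a)\e^{-(1+\varepsilon)\tau}\big)$. As $\log_+x\le2\sqrt x$, one has $\int_{KJ}\d a\,n(a)\le2$ on $\G_\varepsilon$. The definition of $\Psi$ gives
$$
\|\psi_\alpha\|_{B_1}\le(1+Cg\A(a))\|\Phi_\alpha\|_{B_1}.
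$$
By \eqref{eq:far} and the inequality $\log(1+x)\le\sqrt x$, the indices which are not central contribute at most $K^C(1+\A(a))^{1/2}\exp(-K^{1/5})$. On $\G_\varepsilon$, the integral of this quantity over $KJ$ is $o(1)$. Each central index contributes at most
\begin{equation}\label{eq:first}
\tau\big(1+\varepsilon+o(1)\big)+n(a).
\end{equation}
There are $\O(K^2)$ of them, so the terms $n(a)$ contribute $o(1)$ to \eqref{eq:Ig}. The first statement now follows from \eqref{eq:real} and Lemma \ref{lem:frame}$(ii)$.

Under (G) we also use the identity $\psi_\alpha=\big(1-R(-a)gV_\sharp\big)\Psi_{Y_+}(-a)\overline{e_\alpha}$. Together with \eqref{eq:Vsharp} and Lemma \ref{lem:beam}, it shows that a central index contributes at most
\begin{equation}\label{eq:second}
\tau\Big(\frac{X(\ell_\alpha)}{2t}+\varepsilon+o(1)\Big)+n(a).
\end{equation}
Taking the smaller of \eqref{eq:first} and \eqref{eq:second}, we can replace $1_{\{|z|\le4\}}$ by $\min(1,X/2t)$ in the first statement. It remains to note that $X/2t-\min(1,X/2t)=\big(\Gamma_0(\ell,t,0)-1\big)_+$.
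\end{proof}

The first part of this proposition already determines the exponent.

\begin{Theorem}\label{thm:generic}
Suppose that $U,W\in C_{\rm c}^\infty(B_1)$ are real, with $W\ge0$ and $W\not\equiv0$, and let $V$ be given by \eqref{eq:V} with $\varphi$ as in \eqref{eq:phi}. Then $N(g)\le Cg^3$ for large $g$ and every realization. With probability $1-\O(g^{-\infty})$, the operator $H_g$ has at least $c\,(g/\varphi(g))^3$ eigenvalues $\lambda$ with $|\lambda|^{1/2}\le g/\varphi(g)$ and $\im\lambda\le-cg$.

Almost surely there is a set $\EE\subset(0,\infty)$ of finite Lebesgue measure such that this lower bound holds for all $g\notin\EE$, and
$$
\lim_{g\to\infty,\ g\notin\EE}\frac{\log\dim\H_\ads(H_g)}{\log g}=3 .
$$
\end{Theorem}

\begin{proof}
The upper bound follows from \eqref{eq:location} and Lemma \ref{lem:growth}$(ii)$. Choose $\chi\not\equiv0$ supported in an interval $[t_0,2t_0]$, with $t_0<1/4$ so small that the double integral in Proposition \ref{prop:lower} is positive. For small $\varepsilon$ we get $I_g(0)\ge c$ on $\G_\varepsilon$. The sum defining $I_g(0)$ has $\O(K^3)$ non-zero terms by Lemma \ref{lem:growth}$(ii)$, and each of them has $\beta_j\le C$ by \eqref{eq:location}. Hence at least $c'K^3$ terms have $\beta_j\ge c'$. The corresponding eigenvalues satisfy $|k_j|\le K$ and $\im k_j^2=-2t_j\beta_jg\le-2t_0c'g$.

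The probability of failure is integrable in $g$. By Fubini's theorem, the set of couplings at which the lower bound fails has almost surely finite measure. We add to it the discrete set outside which $N(g)=\dim\H_\ads(H_g)$.
\end{proof}

Since $U$ is arbitrary, the theorem shows that for each fixed $W$ the exponent $3$ is attained for a prevalent set of smooth real parts, in the sense of \cite{HSY}.

We come to the main result. For $T\in(0,\infty]$, let $N(g,T)$ be the number of eigenvalues $\lambda$ of $H_g$ with $|\lambda|^{1/2}<Tg/\varphi(g)$.

\begin{Theorem}\label{thm:Weyl}
Suppose that the assumptions of Theorem \ref{thm:generic} and condition (G) hold. Then $N(g)\le C(g/\varphi(g))^3$ for large $g$ and every realization. For each $T\in(0,\infty]$ and each $\delta>0$,
\begin{equation}\label{eq:Weyl}
\bigg|\Big(\frac{\varphi(g)}g\Big)^3N(g,T)-\frac1{24\pi^3}\int\d\ell\,L(\ell)\min\Big(T,\frac{X(\ell)}2\Big)^3\bigg|\le\delta
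\end{equation}
with probability $1-\O(g^{-\infty})$. Almost surely there is a set $\EE\subset(0,\infty)$ of finite Lebesgue measure such that
$$
\lim_{g\to\infty,\ g\notin\EE}\Big(\frac{\varphi(g)}g\Big)^3\dim\H_\ads(H_g)=\frac1{192\,\pi^3}\int\d\ell\,L(\ell)\,X(\ell)^3 .
$$
\end{Theorem}

\begin{proof}
The upper bound follows from Corollary \ref{cor:free}$(iii)$ and Lemma \ref{lem:growth}$(ii)$.

We first differentiate $I$ at $0$. A line which does not meet $\Omega$ has $\Gamma_0\le2|\beta|$, and does not contribute for small $\beta$. Let $\ell$ be a line which meets $\Omega$. Then $\Gamma_0(\ell,t,\cdot)$ is the maximum of a compact family of affine functions with slopes $-(s'-s)\in[-2,2]$. Its value at $0$ is $X(\ell)/2t$. This value is attained exactly when $s<s'$ and the segment between the two points contains $\ell\cap\Omega$. The one-sided derivatives at $0$ therefore lie between $-\diam(\ell\cap\overline\Omega)$ and $-L(\ell)$. By (G), both equal $-L(\ell)$ for almost every such line. The set where $X(\ell)=2t$ is a null set in $(\ell,t)$, so dominated convergence gives
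$$
-I'(0)=\frac1{8\pi^3}\int\d\ell\,L(\ell)\int_0^{X(\ell)/2}\d t\,\chi(t)\,t^2 .
$$

Now let $n_g(\chi):=K^{-3}\sum_{\beta_j>0}\chi(t_j)$. For $\beta>0$ one has, term by term,
$$
I_g(0)-I_g(\beta)\le\beta\,n_g(\chi)\le I_g(-\beta)-I_g(0).
$$
If $\beta\le1/20$, Propositions \ref{prop:upper} and \ref{prop:lower} thus give, on $\G_\varepsilon$,
$$
\frac{I(0)-I(\beta)-C\varepsilon}\beta-o(1)\le n_g(\chi)\le\frac{I(-\beta)-I(0)+C\varepsilon}\beta+o(1).
$$
We choose first $\beta$ and then $\varepsilon$ small, and we apply Proposition \ref{prop:Wegner}. It follows that for each $\delta>0$ one has $|n_g(\chi)+I'(0)|\le\delta$ with probability $1-\O(g^{-\infty})$.

It remains to remove the cutoff. By Corollary \ref{cor:free}$(iii)$, the $t_j$ corresponding to eigenvalues are bounded. Let $t_0>0$. By \eqref{eq:location} and Lemma \ref{lem:growth}$(ii)$, at most $(Ct_0^3+o(1))K^3$ eigenvalues have $t_j\le t_0$, and all the others satisfy $|k_j|=t_jK(1+o(1))$. Approximating the characteristic function of $(0,T)$ from above and from below by functions $\chi$, we obtain \eqref{eq:Weyl}.

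Finally, take $T=\infty$. By Fubini's theorem, the set $\EE_n$ of couplings $g\ge1$ at which \eqref{eq:Weyl} fails for $\delta=1/n$ has almost surely finite measure. Choose $g_n$ such that $\EE_n\cap[g_n,\infty)$ has measure at most $2^{-n}$. We let $\EE$ be the union of these sets and of the discrete set outside which $N(g)=\dim\H_\ads(H_g)$.
\end{proof}

We close with two consequences of Theorem \ref{thm:generic}. The first one concerns the hypothesis under which \eqref{eq:Lev} is proved in \cite{AFR}. The second one is stated in the semiclassical notation of \cite{CF}, where $\hbar=g^{-1/2}$ and $E_j$ are the eigenvalues of $-\hbar^2\Delta+V$.

\begin{Corollary}
Under the assumptions of Theorem \ref{thm:generic}, the following properties hold almost surely.
\begin{enumerate}[label=(\roman*)]
\item There are arbitrarily large couplings for which the scattering matrix of $H_g$ fails to be invertible at some positive energy.
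\item For all $p,s\ge0$, as $g\to\infty$ outside $\EE$,
$$
\sum_j|E_j|^{-s}\dist\big(E_j,[0,\infty)\big)^p\ge\hbar^{-6+2s+o(1)}.
$$
For every $s<3/2$ this exceeds the Weyl order $\hbar^{-3}$ by a power of $\hbar^{-1}$.
\end{enumerate}
\end{Corollary}

\begin{proof}
$(i)$ The zeros of $D$ depend continuously on $g$, those in the upper half-plane satisfy \eqref{eq:location}, and none lies on $[0,\infty)$. Hence $N(g)$ is constant near every coupling for which $D$ has no zero on $(-\infty,0)$. By \eqref{eq:DS}, $D(-a)=0$ means that $S(a)$ is not invertible. Since $N(g)$ is unbounded, this must happen for arbitrarily large $g$.

$(ii)$ One has $E_j=\lambda_j/g$, where $\lambda_j$ are the eigenvalues of $H_g$. By Theorem \ref{thm:generic}, at least $g^{3-o(1)}$ of them satisfy $|E_j|\le g$ and $\im E_j\le-c$.
\end{proof}

\end{document}
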